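# The critical exponent in the $L^p$ Malgrange–Ehrenpreis theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero constant coefficient differential operator on $\mathbb R^n$ has a fundamental solution mapping $L^p_{\rm comp}$ to $L^p_{\rm loc}$ whenever $|1/p-1/2|<3/(2n)$. The constant $3/(2n)$ is optimal for every $n\ge3$. The proof rests on a multiplier theorem that is uniform over polynomials of bounded degree and has no curvature hypothesis. We also answer Marcel Riesz's question on local integrability of fundamental solutions of hypoelliptic operators in dimensions 3, 11, 12 and 13.

## 1. Introduction

Let $P\neq0$ be a complex polynomial on $\mathbb R^n$. Write $D=-i\partial$ and $s=|1/p-1/2|$. Call $E$ an *$L^p$ fundamental solution* if $P(D)E=\delta$ and $f\mapsto E*f$ is continuous from $L^p_{\rm comp}$ to $L^p_{\rm loc}$. If such an $E$ exists and $\Omega$ is bounded and open, then $P(D)u=f\in L^p(\Omega)$ has a solution in $L^p(\Omega)$, and Hörmander's inequality holds in $L^p$:
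$$\|u\|_p\le C\|P(D)u\|_p,\qquad u\in C_c^\infty(\Omega).\tag{1}$$
We ask for which $p$ every operator on $\mathbb R^n$ has an $L^p$ fundamental solution.

### Previous results

For $p=2$ every operator has one, by work of Malgrange and Hörmander (see [6] and [7, Chapter X]). Littman [11] showed that (1) fails for the wave operator when the dimension and $p$ are large. Much is known for special classes, such as elliptic and wave operators; see also Kenig and Tomas [9] on the global problem for second order operators. I know of no earlier positive result covering all operators, for any $n\ge3$ and any $p\ne2$.

A related question of M. Riesz asks whether hypoelliptic operators always have locally integrable fundamental solutions. Hörmander [8] proved that the answer is yes for $n=2$ and no for $n\ge14$, leaving $3\le n\le13$ open.

### New results

**Theorem 1.** *Let $1\le p\le\infty$.*

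*(i) If $s<3/(2n)$, every $P(D)\neq0$ has an $L^p$ fundamental solution. More precisely, for each $\varrho>0$ there is one fundamental solution $E$ such that, for all these $p$,*
$$\|e^{-\varrho|x|}(E*f)\|_p\le C_p\|e^{\varrho|x|}f\|_p,\qquad f\in L^p_{\rm comp}.$$

*(ii) If $s>3/(2n)$, or if $n=3$ and $s=1/2$, the Schrödinger operator on $\mathbb R\times\mathbb R^{n-1}$ has no $L^p$ fundamental solution. If moreover $p>2$, it violates (1) on every nonempty open set.*

In $\mathbb R^3$ the exact range is therefore $1<p<\infty$. For $n\ge4$ the critical exponents are $2n/(n+3)$ and $2n/(n-3)$; these two values themselves are not decided here. The easy case $n\le2$ is included for completeness.

**Theorem 2.** *Every fundamental solution of a hypoelliptic operator $P(D)$ on $\mathbb R^3$ is locally integrable. For $n\ge11$, the operator with symbol*
$$\tau^3-|\xi|^4+i\tau|\xi|^2,\qquad(\xi,\tau)\in\mathbb R^{n-1}\times\mathbb R,$$
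*is hypoelliptic and has no locally integrable fundamental solution.*

Theorem 2 leaves Riesz's question open for $4\le n\le10$.

The main work is a multiplier theorem. Fix a degree $d$, a compact semialgebraic set $\Gamma\subset\mathbb R^N$, and a family $\mathcal F$ of smooth functions supported in $\Gamma$ and bounded in $C^n$. A *datum* $\mathcal D=(F,Q,B,\mathcal E)$ consists of $F\in\mathcal F$, a polynomial map $Q:\mathbb R^n\to\mathbb R^N$ of degree at most $d$, a closed parallelepiped $B$, and a closed ellipsoid $\mathcal E$ centred at $0$. Let $2B$ be the concentric double of $B$. We require that $S=Q^{-1}(\Gamma)\cap2B$ be nonempty and that
$$|Q(\xi+h)-Q(\xi)|\le1\qquad(\xi\in S,\ h\in\mathcal E).\tag{2}$$
Put
$$m_{\mathcal D}=(F\circ Q)1_B,\qquad \Psi=\frac{|S+\mathcal E|}{|\mathcal E|},\qquad L=\min\{\lambda\ge1:B-B\subset\lambda\mathcal E\}.$$
Write $\|m\|$ for the norm of $m(D)$ on $L^p(\mathbb R^n)$.

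**Theorem 3.** *Let $n\ge2$, $1<p<\infty$, $\varepsilon>0$ and*
$$\beta>\max\Big\{\frac{2s}3,\ \frac{ns-1/2}{n-1}\Big\}.$$
*Then $\|m_{\mathcal D}\|\le C\Psi^\beta L^\varepsilon$, with $C$ independent of the datum.*

For a thin spherical shell, the second exponent gives the Bochner–Riesz exponent.

### Method

Garetto [5] applies Hörmander's construction of fundamental solutions to a whole net of polynomials, with constants independent of the coefficients, and treats the net as a single generalized object. We use Hörmander's construction in the form employed there. Applied to the translates $P(\xi+\cdot)$, it reduces Theorem 1(i) to Theorem 3. To prove Theorem 3, loosely in the spirit of [5], we treat a sequence of nearly extremal polynomials as one polynomial with generalized coefficients, and study its limiting geometry along an ultrafilter.

The analytic inputs are Bourgain–Demeter decoupling [1] and the iteration of Pramanik and Seeger [15]. Treating degenerate sets first, by induction on dimension, is in the spirit of Li and Yang [10].

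## 2. Tools

In Sections 2 and 3 we assume $2\le p<\infty$. This suffices by duality.

### Multipliers

The norm $\|m\|$ is submultiplicative and affinely invariant, and $\|m\|\le\|\check m\|_1\le C\|m\|_{H^n}$. The indicator of a convex polyhedron with boundedly many faces has bounded norm.

By *tiles* $\theta$ we mean the preimages, under an affine surjection $\mathbb R^n\to\mathbb R^k$, of a lattice tiling by parallelepipeds. Choose translated smooth cutoffs $\chi_\theta$ equal to $1$ on $\theta$. Interpolation between $p=2$ and $p=\infty$ gives
$$\Big(\sum\|\chi_\theta(D)f\|_p^p\Big)^{1/p}\le C\|f\|_p,\qquad \Big\|\sum\chi_\theta(D)f_\theta\Big\|_p\le C\Big(\sum\|f_\theta\|_p^{p'}\Big)^{1/p'}.\tag{3}$$
With Hölder's inequality, this proves the following.

**(M1)** If $m$ is supported in $M$ tiles, then $\|m\|\le CM^{2s}\max_\theta\|m1_\theta\|$.

Put $\gamma_r=\max\{rs,\,2rs-2/p\}$. Suppose $\hat f$ is supported within $O(b^{-2})$ of a bounded piece of the graph of $\sum_{i\le r}\pm w_i^2$. The $\ell^p$ decoupling theorem [1] states that, for every $\kappa>0$,
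$$\|f\|_p\le C_\kappa b^{\gamma_r+\kappa}\Big(\sum\|1_\theta(D)f\|_p^p\Big)^{1/p},$$
where the tiles are $w$-cubes of side comparable to $1/b$. Rescaling, Fubini's theorem and (3) give the form we need.

**(M2)** Let $(w,\sigma)\in\mathbb R^r\times\mathbb R$ be part of an affine coordinate system. Let $H$ be symmetric with $|H|,|H^{-1}|\le C_0$. Suppose $m$ is supported where
$$|w|\le C_0\rho,\qquad|\sigma-\langle Hw,w\rangle|\le C_0\rho^2/b^2 .$$
Then $\|m\|\le C_{\kappa,C_0}b^{\gamma_r+\kappa}\max_\theta\|m1_\theta\|$, for a tiling in $w$ that is independent of $m$ and whose tiles have $w$-diameter at most $\rho/(2b)$.

### Tame geometry

"Definable" refers to the o-minimal structure $\mathbb R_{\rm an,exp}$, which contains all semialgebraic sets. We use definable choice, dimension theory and analytic cell decomposition [3, 4].

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $\nu$ are taken along it, and "most $\nu$" means a set belonging to it. A sequence of sets or maps is *uniformly definable* if its terms belong to one definable family. The parameters may be unbounded.

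**(O1)** Volumes in a semialgebraic family of bounded sets are definable functions of the parameters [2].

**(O2)** The pointwise limit of a bounded, uniformly definable sequence of functions is definable. This follows from the Marker–Steinhorn theorem [13] that all types over $\mathbb R$ are definable: if $A_\nu$ is uniformly definable, then $\{y:y\in A_\nu\text{ for most }\nu\}$ is definable.

**(O3)** Given finitely many definable sets, there is a finite definable $C^2$ Verdier stratification of $\mathbb R^n$ compatible with them [12]. Thus each point of a stratum $Z$ has a neighbourhood in which
$$\operatorname{dist}(h,T_{z'}Z')\le C|z-z'||h|\qquad(z\in Z,\ h\in T_zZ),$$
where $Z'$ is the stratum containing $z'$.

**(O4)** Let $f_\nu$ be uniformly bounded, uniformly definable maps on an open cube $O\subset\mathbb R^j$. Then there is a ball in $O$ on which most $f_\nu$ are uniformly bounded in $C^2$.

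To see this, use the Yomdin–Gromov parametrization theorem of Pila and Wilkie [14]. It covers $O$ by the images of boundedly many maps $\alpha:(0,1)^j\to O$, with $\alpha$ and $f_\nu\circ\alpha$ uniformly bounded in $C^2$. By comparison of volumes, one such $\alpha$ has $|\det\alpha'|\ge c$ at a point at distance at least $c$ from the boundary. The inverse function theorem then bounds $f_\nu$ in $C^2$ on a ball of fixed radius. Take the limit of the centres and halve the radius.

## 3. Proof of Theorem 3

### 3.1. An extremal sequence

**Lemma 4.** *In every dimension, $\|m_{\mathcal D}\|\le C\Psi^{1/2}$. If $Q^{-1}(\Gamma)\subset B$, then also $\|\check m_{\mathcal D}\|_1\le C\Psi^{1/2}$.*

*Proof.* We may assume $\mathcal E$ is the unit ball. By (2) and equivalence of norms on polynomials, all derivatives of $Q$ are bounded on $S+\mathcal E$. Choose $\chi$ supported in $S+\mathcal E$, equal to $1$ on $S$, with bounded derivatives. Then $\|\chi\,(F\circ Q)\|_{H^n}\le C\Psi^{1/2}$ and $m_{\mathcal D}=\chi\,(F\circ Q)1_B$. In the second case the factor $1_B$ can be dropped. ∎

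Suppose Theorem 3 is false. Put $W=\Psi^\beta L^\varepsilon$. The numbers
$$\Lambda_\nu=\sup\{\|m_{\mathcal D}\|/W(\mathcal D):W(\mathcal D)\le\nu\}$$
are finite by Lemma 4, and they tend to infinity. Choose data $\mathcal D_\nu$, with multipliers $m_\nu$, such that $W_\nu\le\nu$ and $\|m_\nu\|\ge\Lambda_\nu W_\nu/2$. Then
$$\|m_{\mathcal D}\|\le2\,\frac{W(\mathcal D)}{W_\nu}\,\|m_\nu\|\qquad\text{whenever }W(\mathcal D)\le W_\nu.\tag{4}$$
Since $1\le\Psi\le(2L)^n$, Lemma 4 also gives $\delta_\nu:=1/L_\nu\to0$. After affine changes of variables, $\mathcal E_\nu$ is the ball of radius $\delta_\nu$ and $2B_\nu$ lies in the closed unit ball.

For an $L^p$ multiplier $g$, define
$$[g]=\lim_\nu\frac{\|gm_\nu\|}{\|m_\nu\|}.$$
This is a seminorm, and $[gg']\le\|g\|\,[g']$. Statements (M1) and (M2) hold for it, since finite maxima commute with the limit.

Call a compact set $Y$ *negligible* if there are functions $\psi\in C_c^\infty$, each equal to $1$ near $Y$, with $[\psi]$ arbitrarily small. The closed unit ball is not negligible, since there $[\psi]=1$. We shall reach a contradiction by proving that every compact definable set is negligible.

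**Lemma 5.** *For parallelepipeds $B$ and $\Theta$,*
$$\|(F\circ Q)1_B1_\Theta\|\le C\sup_{B'}\|(F\circ Q)1_{B'}\|,$$
*where $B'$ ranges over parallelepipeds with $2B'\subset2B\cap2\Theta$.*

*Proof.* Let $B^0,\Theta^0$ be the translates centred at $0$. John's theorem gives a centred parallelepiped $B^*$ with $2B^*\subset B^0\cap\Theta^0\subset C_nB^*$. By a packing argument, $B\cap\Theta$ is covered by boundedly many sets $B_i=\xi_i+B^*$ with $\xi_i\in B\cap\Theta$. These satisfy $2B_i\subset2B\cap2\Theta$. Now use
$$1_{B\cap\Theta}=1_{B\cap\Theta}\sum_i1_{B_i}\prod_{l<i}(1-1_{B_l}).\qquad∎$$

**Points are negligible.** Let $\Theta$ be a cube of side $1/K$ centred at the given point. Apply Lemma 5 to $\mathcal D_\nu$, keeping the ellipsoid $\mathcal E_\nu$. Here and below we discard boxes $B'$ whose multiplier is zero. For most $\nu$, the resulting data satisfy $\Psi'\le\Psi_\nu$ and $L'\le CL_\nu/K$. So (4) gives $[1_\Theta]\le CK^{-\varepsilon}$ for large $K$. A rescaled bump function supported in $\Theta$ obeys the same bound.

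### 3.2. The limiting geometry

Put $X_\nu=S_\nu+\mathcal E_\nu$ and
$$\mu(z,\rho)=\lim_\nu\frac{|X_\nu\cap\{\xi:|\xi-z|<\rho\}|}{|X_\nu|}.$$
For $\xi\in S_\nu$ and $h\in\mathbb R^n$, put
$$\omega_\nu(\xi,h)=\delta_\nu^{-1}\operatorname{dist}(\xi+\delta_\nu h,S_\nu)+|Q_\nu(\xi+\delta_\nu h)-Q_\nu(\xi)|.$$
By (2),
$$\text{the polynomials }h\mapsto Q_\nu(\xi+\delta_\nu h),\ \xi\in S_\nu,\text{ have uniformly bounded coefficients.}\tag{5}$$
Let $V_z$ be the set of $h$ such that $\omega_\nu(\xi_\nu,h)\to0$ whenever $\xi_\nu\in S_\nu$ and $\xi_\nu\to z$. These are the directions in which the data are asymptotically invariant near $z$.

**Lemma 6.** *Let $Y$ be definable of dimension $j\ge1$. Outside a definable subset of smaller dimension, each point of $Y$ has an open neighbourhood $U\subset\mathbb R^n$ with the following properties.*

*(a) $Y\cap U$ is an analytic $j$-manifold. The maximal rank $r$ of its second fundamental form, taken over all normal directions, is constant.*

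*(b) $\mu(z,\rho)\le C\rho^j$ for $z\in Y\cap U$ and $\rho>0$.*

*(c) $\operatorname{dist}(h,V_{z'})\le C|z-z'||h|$ for $z\in Y\cap U$, $z'\in U$ and $h\in T_zY$.*

*Proof.* Part (a) follows from cell decomposition.

(b) The function $g(z)=\sup_\rho\rho^{-j}\mu(z,\rho)$ is definable by (O1) and (O2). The values of $\mu$ on disjoint balls have sum at most $1$. By Vitali's covering lemma, $\{g>\lambda\}$ has $j$-dimensional Hausdorff content $O(1/\lambda)$. Hence $\{g=\infty\}$ has dimension less than $j$. Off a further set of smaller dimension, $g|_Y$ is continuous, and so locally bounded.

(c) Consider the compact sets $G_\nu(h,c)=\{\xi\in S_\nu:\omega_\nu(\xi,h)\ge c\}$. We have $h\notin V_z$ exactly when $\operatorname{dist}(z,G_\nu(h,c))\to0$ for some $c>0$. By (O2), the relation $h\in V_z$ is definable.

We claim that on every definable $C^1$ manifold $Z$, the inclusion $T_zZ\subset V_z$ holds off a set of smaller dimension. This is clear in dimension zero. If it fails in positive dimension, cell decomposition and definable choice give a definable $C^1$ chart $\gamma:O\to Z$ and definable functions $e(y)$ and $c(y)>0$ such that
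$$\operatorname{dist}\big(\gamma(y),G_\nu(h(y),c(y))\big)\to0,\qquad h(y)=\gamma'(y)e(y),$$
for every $y\in O$. Choose, uniformly definably, a point $\xi_\nu(y)\in G_\nu(h(y),c(y))$ nearest to $\gamma(y)$. If this set is empty, choose a point of $S_\nu$ instead.

The maps $(\xi_\nu,Q_\nu\circ\xi_\nu)$ are uniformly bounded. By (O4), most of them are uniformly bounded in $C^2$ on a fixed ball. Let $y$ be its centre. Since $\xi_\nu\to\gamma$ pointwise, the $C^2$ bound gives $\xi_\nu'(y)\to\gamma'(y)$. The points $\xi_\nu^*=\xi_\nu(y+\delta_\nu e(y))\in S_\nu$ therefore satisfy
$$\xi_\nu^*=\xi_\nu(y)+\delta_\nu h(y)+o(\delta_\nu),\qquad Q_\nu(\xi^*_\nu)-Q_\nu(\xi_\nu(y))=O(\delta_\nu).$$
By (5), $\omega_\nu(\xi_\nu(y),h(y))\to0$. This contradicts $\xi_\nu(y)\in G_\nu(h(y),c(y))$ and proves the claim.

By descending induction on dimension, $\mathbb R^n$ has a finite partition into definable $C^1$ manifolds $Z$ with $T_zZ\subset V_z$ at every point. This property survives refinement. Refine the partition to a Verdier stratification compatible with $Y$, and discard the strata in $Y$ of dimension less than $j$. Then (O3) gives (c). ∎

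### 3.3. A gain on thin boxes

**Lemma 7.** *Let $Y,j,U$ be as in Lemma 6, and fix $C_0$. Let $\Pi$ be a linear subspace of dimension $k$, and let $l\le k$. Let $\Theta$ be a parallelepiped with $2\Theta\subset U$. Suppose $2\Theta$ is covered by at most $C_0K^l$ balls of radius $C_0/K$, whose centres $z$ lie in $Y\cap U$ and satisfy*
$$\operatorname{dist}(h,T_zY)\le C_0|h|/K\qquad(h\in\Pi).$$
*Then $[1_\Theta]\le CK^{-(j+k-l)\beta}$ for $K\ge K_0$. The constants $C,K_0$ do not depend on $K,\Theta,\Pi$.*

*Proof.* We stretch the ellipsoid along $\Pi$. Let $\mathcal E^*$ have semiaxes $cK$ in $\Pi$ and $c$ in $\Pi^\perp$. We claim that, for a small $c>0$ independent of $K$, most $\nu$ satisfy
$$\omega_\nu(\xi,h)\le1\qquad(\xi\in S_\nu\cap2\Theta,\ h\in\mathcal E^*).\tag{6}$$

Otherwise choose violating pairs $(\xi_\nu,h_\nu)$, with limit $(z',h)$. Some centre $z$ is within $C_0/K$ of $z'$. By hypothesis, $h$ is within $O(c)$ of a vector in $T_zY$ of length at most $cK$. Lemma 6(c) then gives $h'\in V_{z'}$ with $|h-h'|\le Cc$.

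By the definition of $V_{z'}$ and (5), there are points $\xi_\nu^*\in S_\nu$ with
$$\xi_\nu^*=\xi_\nu+\delta_\nu h'+o(\delta_\nu),\qquad Q_\nu(\xi_\nu^*)-Q_\nu(\xi_\nu)\to0 .$$
The point $\xi_\nu+\delta_\nu h_\nu$ is within $(Cc+o(1))\delta_\nu$ of $\xi_\nu^*$. Applying (5) at $\xi_\nu^*$ gives $\lim\omega_\nu(\xi_\nu,h_\nu)\le C'c$, with $C'$ independent of $K$. For small $c$ this is a contradiction, which proves (6).

Apply Lemma 5 and equip each $B'$ with the ellipsoid $\mathcal E'=\delta_\nu\mathcal E^*$. By (6), condition (2) holds and $S'+\mathcal E'\subset X_\nu$. For most $\nu$, the set $S'+\mathcal E'$ also lies in the union of the doubled covering balls. Lemma 6(b) gives
$$|S'+\mathcal E'|\le CK^{l-j}|X_\nu|.$$
Since $|\mathcal E'|=c^nK^k|\mathcal E_\nu|$, we obtain $\Psi'\le CK^{l-j-k}\Psi_\nu$. Also $L'\le L_\nu/c$. For large $K$ we have $W'\le W_\nu$, and (4) finishes the proof. ∎

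### 3.4. Decoupling at a generic point

**Lemma 8.** *A point of $Y$ at which Lemma 6 applies has a negligible compact neighbourhood in $Y$.*

*Proof.* If $j=n$, apply Lemma 7 to a fixed small cube $\Theta$ with $k=l=n$, and let $K\to\infty$. This gives $[1_\Theta]=0$. Assume now that $j\le n-1$.

**Step 1: an affine ruling.** Choose affine coordinates $(\eta,\zeta,\tau)\in\mathbb R^r\times\mathbb R^{j-r}\times\mathbb R^{n-j}$, centred at the point, in which $Y$ is locally a graph $\tau=\phi(\eta,\zeta)$ and $\partial_\eta^2\phi_1$ is invertible. Groups of variables of dimension zero are omitted. Every linear combination of the Hessians $\phi_i''$ has rank at most $r$.

Use $v=\nabla_\eta\phi_1$ and $\zeta$ as local coordinates on $\mathbb R^j$. Since $\phi_1''$ has rank $r$, the function $\nabla_\zeta\phi_1$ depends only on $v$. The partial Legendre transform $v\cdot\eta-\phi_1$ has $\zeta$-gradient $-\nabla_\zeta\phi_1$, so it is affine in $\zeta$. Its $v$-gradient is $\eta$. Hence the level sets of $v$ are affine:
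$$\eta=\alpha(v)+A(v)\zeta .$$
Along them $\nabla\phi_1$ is constant, so their directions lie in $\ker\phi_1''$.

Each form $\phi_i''$ vanishes on $\ker\phi_1''\times\ker\phi_1''$. Otherwise, taking a Schur complement would show that $\phi_1''+\lambda\phi_i''$ has rank greater than $r$ for small $\lambda\ne0$. Thus every $\phi_i$ is affine on each level set.

For fixed $v$, define affine coordinates $(w,\zeta,\sigma)$ on $\mathbb R^n$ by
$$w=w_v=\eta-\alpha(v)-A(v)\zeta,\qquad\sigma_1=\tau_1-\ell_v(\eta,\zeta),$$
$$\sigma_i=\tau_i-\phi_i(\alpha(v)+A(v)\zeta,\zeta)\quad(i\ge2).$$
Here $\ell_v$ is the common tangent affine function of $\phi_1$ along the level set. In these coordinates $Y$ is a graph $\sigma=g(w,\zeta)$, with
$$g_1=\langle H(v,\zeta)w,w\rangle+O(|w|^3),\qquad g_i(0,\zeta)=0.\tag{7}$$
All these functions are smooth uniformly in $v$, and $H$ is uniformly invertible.

Fix $\chi_0(\eta,\zeta)$ equal to $1$ near $0$, with sufficiently small support. From now on $v$ ranges over the image of this support, and $I_0$ is a small cube containing its $\zeta$-projection. Let $\chi$ denote a bump function equal to $1$ on the unit cube $\{|\cdot|_\infty\le1\}$. Set
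$$\psi_K=\chi_0(\eta,\zeta)\,\chi\big(K^2(\tau_1-\phi_1)\big)\prod_{i\ge2}\chi\big(K(\tau_i-\phi_i)\big).$$
All $\psi_K$ equal $1$ near one fixed compact neighbourhood of our point in $Y$. It suffices to prove $\liminf_{K\to\infty}[\psi_K]=0$.

**Step 2: iteration.** Fix $\kappa>0$. Let $b$ be a large integer and $K$ a large power of $b$. For cubes $I$ of side $b^{-2}$ meeting $I_0$, put
$$\Sigma(v,\rho,I)=\{|w_v|_\infty\le\rho,\ \zeta\in I\},\qquad M(\rho)=\sup_{v,I}\,[\psi_K1_{\Sigma(v,\rho,I)}].$$
Cutting $(\eta,\zeta)$-space into cubes of side $cb^{-2}$ gives $[\psi_K]\le C_bM(b^{-2})$.

Suppose $r\ge1$ and $b/K\le\rho\le b^{-2}$. Let $\zeta_I$ be the centre of $I$. By (7), on the support of $\psi_K1_{\Sigma(v,\rho,I)}$,
$$\sigma_1-\langle H(v,\zeta_I)w,w\rangle=O(b^{-2}\rho^2+\rho^3+K^{-2})=O(\rho^2/b^2).$$
So (M2) applies.

If a tile $\theta$ meets this support, choose a common point and let $v'$ be its $v$-coordinate. Then $|v'-v|\le C\rho$, and $w_{v'}$ vanishes at that point. The difference $w_{v'}-w_v$ depends only on $\zeta$, and it oscillates by $O(\rho b^{-2})$ on $I$. For large $b$ it follows that
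$$\theta\cap\Sigma(v,\rho,I)\subset\Sigma(v',\rho/b,I).$$
Since polyhedral cutoffs are bounded, we obtain
$$M(\rho)\le C_\kappa b^{\gamma_r+\kappa}M(\rho/b)\le b^{\gamma_r+2\kappa}M(\rho/b),$$
once $b$ is fixed large enough. Iteration gives
$$[\psi_K]\le CK^{\gamma_r+2\kappa}M(1/K).\tag{8}$$
If $r=0$, then $M$ does not depend on $\rho$, and (8) is immediate.

**Step 3: removing the cutoff.** By (7), the functions $\psi_K\chi(Kw)$ form a bounded subset of $C_c^\infty$ when written in the affine coordinates
$$(Kw,\ \zeta,\ K^2\sigma_1,\ K\sigma_2,\dots,K\sigma_{n-j}).$$
Their multiplier norms are therefore bounded uniformly in $K$ and $v$. Hence $M(1/K)\le C\sup_v[1_{\Theta_v}]$, where
$$\Theta_v=\{|w|_\infty\le1/K,\ \zeta\in I_0,\ |\sigma|_\infty\le C/K\}.$$

We bound $[1_{\Theta_v}]$ in two ways. First, $2\Theta_v$ lies within $O(1/K)$ of the affine piece $\{w=0,\ \sigma=0,\ \zeta\in2I_0\}$ of $Y$. Take $\Pi$ parallel to this piece, with $k=l=j-r$. Lemma 7 gives
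$$[1_{\Theta_v}]\le CK^{-j\beta}.$$
Second, cut $I_0$ into $K^{j-r}$ equal cubes and use (M1). Each resulting box has diameter $O(1/K)$ and is centred at a point $z\in Y$. Lemma 7 applies with $\Pi=T_zY$, $k=j$ and $l=0$. This gives
$$[1_{\Theta_v}]\le CK^{2(j-r)s-2j\beta}.$$

**Step 4: the exponents.** We have proved $[\psi_K]\le CK^{\min(e_1,e_2)+2\kappa}$, where
$$e_1=\gamma_r-j\beta,\qquad e_2=2js-\min\{rs,2/p\}-2j\beta .$$
The hypothesis on $\beta$ says that $\beta>2s/3$ and $\beta>s-\frac1{(n-1)p}$. There are three cases.

- If $rs\ge2/p$, then $e_2=2j\big(s-\frac1{jp}-\beta\big)<0$, because $j\le n-1$.
- If $rs<2/p$ and $r\ge2j/3$, then $e_2\le2j(2s/3-\beta)<0$.
- If $rs<2/p$ and $r<2j/3$, then $e_1=rs-j\beta<0$.

Choosing $\kappa$ small proves the lemma. ∎

### 3.5. Conclusion

We first note a gluing property: a compact set $Y$ is negligible if $Y_0$ and all compact subsets of $Y\setminus Y_0$ are negligible. Indeed, choose $\psi_0=1$ on an open set $U_0\supset Y_0$, with $[\psi_0]<\kappa$. Then choose $\psi_1=1$ near $Y\setminus U_0$, with $\|1-\psi_0\|\,[\psi_1]<\kappa$. The function $\psi_0+(1-\psi_0)\psi_1$ equals $1$ near $Y$ and has seminorm less than $2\kappa$. In particular, finite unions of negligible sets are negligible.

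Now induct on the dimension of a compact definable set $Y$. In dimension zero, $Y$ is finite and hence negligible. In positive dimension, let $Y_0$ be the closure of the exceptional set in Lemma 6. It has smaller dimension, so it is negligible. By Lemma 8, every compact subset of $Y\setminus Y_0$ is negligible. Hence $Y$ is negligible.

Taking $Y$ to be the closed unit ball gives the contradiction. Theorem 3 is proved. ∎

## 4. Proof of Theorem 1(i)

Let $d=\deg P$. Regard the space $\mathcal P$ of complex polynomials of degree at most $d$ as a real Euclidean space, with $|q|^2=\sum|\partial^\alpha q(0)|^2$. Put
$$J(\xi)=P(\xi+\cdot)\in\mathcal P .$$
Then $|J|$ is Hörmander's weight $\widetilde P$, and $|J|\ge c>0$.

**Proposition 9.** *Let $G\in C^\infty(\mathcal P\setminus0)$ be positively homogeneous of degree $-1$. If $s<3/(2n)$, then $G\circ J$ is an $L^p$ multiplier. Its norm is at most $C_{P,p}$ times the $C^n$ norm of $G$ on $\{1/2\le|q|\le2\}$.*

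*Proof.* If $P$ is invariant along a real direction, so is $G\circ J$, and Fubini's theorem reduces the dimension. This only enlarges the allowed range of $p$. The constant case is trivial. So assume that $P$ has no such direction.

**Triangular coordinates.** Let $\mathcal V$ be the real span of the real and imaginary parts of all $\partial^\alpha P$. We claim that, in suitable linear coordinates, $\mathcal V$ contains polynomials
$$q_k=\xi_k+g_k(\xi_1,\dots,\xi_{k-1}),\qquad1\le k\le n.\tag{9}$$
Suppose $\xi'=(\xi_1,\dots,\xi_{k-1})$ has been chosen, and complete it to coordinates $(\xi',\xi'')$. Take $q\in\mathcal V$ of least degree among those that depend on $\xi''$. All first derivatives of $q$ are independent of $\xi''$. So every derivative of $\nabla_{\xi''}q$ vanishes, and $q=a\cdot\xi''+g(\xi')$ with $a\ne0$. Take $\xi_k=a\cdot\xi''$. This proves the claim.

We have $|q_k|\le C|J|$, and $(q_1,\dots,q_{n-1})$ is a volume-preserving bijection of $\mathbb R^{n-1}$. Hence the set $\{|J|\le R\}$ has diameter at most $C(1+R)^C$, and its projection along the $\xi_n$-axis has measure at most $CR^{n-1}$.

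**Decomposition.** For $y'=(y_1,\dots,y_d)\in\mathcal P^d$, let
$$\lambda(y')=\Big(\sum_{k=1}^d|y_k|^{2d!/k}\Big)^{1/(2d!)}.$$
Then $\lambda(ty_1,\dots,t^dy_d)=t\lambda(y')$ for $t>0$. Choose $\vartheta\in C_c^\infty(1/2,2)$ with $\sum_{i\in\mathbb Z}\vartheta(2^iu)=1$ for $u>0$. Set
$$F(y_0,y')=G(y_0)\vartheta(|y_0|)\vartheta(\lambda(y')),\qquad\Gamma=\{|y_0|,\lambda(y')\in[1/2,2]\},$$
$$Q_{R,t}=R^{-1}(J,\ t\partial_nJ,\dots,t^d\partial_n^dJ).$$
Since $\partial_nq_n=1$, we have $|\partial_nJ|\ge c$. Therefore
$$G\circ J=\sum_{R,t\in2^{\mathbb Z}}R^{-1}\,F\circ Q_{R,t}.\tag{10}$$
Since also $|\partial_n^kJ|\le C|J|$, only terms with $R\ge c$ and $c\le t\le CR$ can be nonzero.

**The size of each term.** Fix such a term and write $Q=Q_{R,t}$. Let $B$ be a cube of side $C(1+R)^C$ containing $S=Q^{-1}(\Gamma)$, and put
$$\mathcal E=\{h_1^2+\dots+h_{n-1}^2+h_n^2/t^2\le c_0^2\}.$$
The derivatives $\partial_1Q,\dots,\partial_{n-1}Q,t\partial_nQ$ are obtained from $Q$ by linear maps independent of $R$ and $t$. Thus $|Q(\xi+h)-Q(\xi)|\le Cc_0$ for $\xi\in S$ and $h\in\mathcal E$. For small fixed $c_0$, condition (2) holds. Moreover, $t\partial_nQ=(y',0)$ when $Q=(y_0,y')$, so
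$$|Q|\le C,\qquad|t\partial_nQ|\ge c\qquad\text{on }S+\mathcal E .$$

For a real polynomial $f$ of one variable and degree at most $d$, the set $\{|f|\le C,\ |f'|\ge c/t\}$ has length $O(t)$. This follows by splitting the line into intervals of monotonicity. Apply it to the components of $Q$. Each line parallel to the $\xi_n$-axis then meets $S+\mathcal E$ in length $O(t)$. With the projection bound, this gives $|S+\mathcal E|\le CR^{n-1}t$. Hence
$$\Psi\le CR^{n-1},\qquad L\le C(1+R)^C.\tag{11}$$

**Summation.** If $n\le2$, Lemma 4 bounds the $L^1$ norm of the kernel of (10) by
$$C\sum_RR^{-1+(n-1)/2}\log(2+R)<\infty.$$
If $n\ge3$, the hypothesis $s<3/(2n)$ implies $1<p<\infty$ and allows us to take $\beta<1/(n-1)$ in Theorem 3. For small $\varepsilon$,
$$\|G\circ J\|\le C\sum_RR^{-1+(n-1)\beta+C\varepsilon}\log(2+R)<\infty.\qquad∎$$

We now use Hörmander's formula in the form employed in [5, Section 2], with a smooth partition of unity on the coefficient space.

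For each $q\in\mathcal P\setminus0$ there is $a\in\mathbb R^n$ with $|a|<\varrho$ such that $z\mapsto q(za)$ has no zeros on the unit circle. By compactness of the unit sphere of $\mathcal P$, there is a finite smooth partition of unity $\sum_a\varphi_a=1$ on $\mathcal P\setminus0$, homogeneous of degree zero, such that
$$|q(za)|\ge c|q|\qquad(q\in\operatorname{supp}\varphi_a,\ |z|=1).$$
Put $G_{a,z}(q)=\varphi_a(q)/q(za)$, and let $k_{a,z}$ be the inverse Fourier transform of $G_{a,z}\circ J$. Define
$$E=\sum_a\oint_{|z|=1}e^{iza\cdot x}\,k_{a,z}\,\frac{dz}{2\pi iz}.\tag{12}$$
Applying $P(D)$ to the integrand gives $e^{iza\cdot x}(\varphi_a\circ J)^\vee$. The mean of $e^{iza\cdot x}$ over the circle is $1$. Summing over $a$ gives $P(D)E=\delta$.

Finally,
$$(e^{iza\cdot x}k_{a,z})*f=e^{iza\cdot x}\big(k_{a,z}*(e^{-iza\cdot x}f)\big),\qquad|e^{\pm iza\cdot x}|\le e^{\varrho|x|}.$$
Proposition 9 applies uniformly in $a$ and $z$, and gives the weighted estimate. ∎

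## 5. Proof of Theorem 1(ii)

We use a standard focusing example, in the spirit of [11]. Let $P(D)=i\partial_t+\Delta_y$ with $y\in\mathbb R^{n-1}$, and assume $0\in\Omega$. Choose a nonzero $a\ge0$ in $C_c^\infty(\{1<|\xi|<2\})$, and put
$$v(t,y)=\int e^{i(y\cdot\xi-t|\xi|^2)}a(\xi)\,d\xi .$$
Then $P(D)v=0$, $v(0)>0$, and $|v|+|\nabla_yv|\le C|t|^{-(n-1)/2}$. By integration by parts, $v$ and $\nabla_yv$ decrease rapidly outside the region $|t|\le|y|\le5|t|$.

Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$, and set $u_R=\chi\cdot v(R^2t,Ry)$. Then
$$P(D)u_R=(P(D)\chi)\,v(R^2t,Ry)+2R\,\nabla_y\chi\cdot(\nabla_yv)(R^2t,Ry).$$
This function vanishes near the origin. For large $R$ it is $O(R^{(3-n)/2})$ on a set $c/R\le|t|\le C/R$, and it is $O(R^{-k})$ elsewhere, for every $k$. Thus
$$\|P(D)u_R\|_p\le CR^{(3-n)/2-1/p},\qquad\|u_R\|_p\ge cR^{-(n+1)/p}.$$
Inequality (1) therefore forces $n/p\ge(n-3)/2$, that is, $1/2-1/p\le3/(2n)$.

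For $n=3$ and $p=\infty$, take $u=\sum_{k=1}^Mu_{2^k}$. Then $u(0)=Mv(0)$. But $\|P(D)u\|_\infty$ is bounded independently of $M$, since the sets $c2^{-k}\le|t|\le C2^{-k}$ have bounded overlap. So (1) fails.

Finally, by duality and reflection, an $L^p$ fundamental solution yields (1) for both $p$ and $p'$. This proves the assertion for $p<2$ as well. ∎

## 6. Proof of Theorem 2

### Dimension three

Let $P$ be hypoelliptic and nonconstant. Then it has no invariant real direction, so $d\ge2$. By [7, Theorem 11.1.3], there is $\kappa>0$ such that $|\partial^\alpha P|\le C|J|^{1-\kappa}$ for all $\alpha\ne0$.

In (9) we may take $q_1$ to be the real or imaginary part of a derivative of order $d-1\ge1$. Then $|q_1|\le C|J|^{1-\kappa}$, and (11) improves to $\Psi\le CR^{2-\kappa}$. Lemma 4 and (10) give
$$\|k_{a,z}\|_1\le C\sum_RR^{-\kappa/2}\log(2+R)<\infty$$
uniformly in $a$ and $z$. So (12) is locally integrable. Any other fundamental solution differs from it by a smooth function.

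### Dimensions $n\ge11$

Write $P=P_1+iP_2$, where $P_1=\tau^3-|\xi|^4$ and $P_2=\tau|\xi|^2$. Under the dilations $\Delta_T(\xi,\tau)=(T^3\xi,T^4\tau)$, these have degrees $12$ and $10$. Their only common real zero is the origin. Hence, for $\rho=|\xi|^{1/3}+|\tau|^{1/4}\ge1$,
$$|P|\ge c\rho^{10},\qquad|\partial^\alpha P|\le C\rho^9\quad(\alpha\ne0).$$
So $P$ is hypoelliptic, by Hörmander's criterion [6].

Suppose it has a locally integrable fundamental solution. Multiplying by a cutoff gives $e\in L^1$ with $P\hat e-1\in\mathcal S$. Let $a\ge0$ be a smooth bump function, positive at the point $\xi=(1,0,\dots,0)$, $\tau=1$, and supported close to it.

Write $\|f\|_A=\|\check f\|_1$. Functions with compactly supported Fourier transform are dense in $L^1$, so $\|a\,(\hat e\circ\Delta_T)\|_A\to0$ as $T\to\infty$. The difference $\hat e-1/P$ decreases rapidly at infinity with all its derivatives. Hence $\|a/(P\circ\Delta_T)\|_A\to0$. With $\lambda=T^2$ and $\varphi=P_1/P_2$, this says that
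$$\|f_\lambda\|_A=o(\lambda^5),\qquad f_\lambda=\frac a{P_2\,(\lambda\varphi+i)}.\tag{13}$$

Choose a nonzero $k\ge0$ in $C_c^\infty(1,2)$, and put $w_\lambda=aP_2\,\hat k(\lambda\varphi)$. The surface $\varphi=0$ is $\tau=|\xi|^{4/3}$, which has nonzero Gaussian curvature. So the phase $t\varphi(\xi,\tau)$ has nondegenerate Hessian in the $n+1$ variables $(t,\xi,\tau)$ on the support of $k(t)a(\xi,\tau)$. Stationary phase gives
$$\|\hat w_\lambda\|_\infty\le C\lambda^{-(n+1)/2}.$$
On the other hand,
$$\int\frac{\hat k(u)}{u+i}\,du=-2\pi i\int e^{-t}k(t)\,dt\ne0.$$
Using $\varphi$ as a coordinate, we get $|\int f_\lambda w_\lambda|\ge c/\lambda$ for large $\lambda$. Therefore $\|f_\lambda\|_A\ge c\lambda^{(n-1)/2}$. For $n\ge11$ this contradicts (13). ∎
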